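# Potential automorphy over CM fields without degree shifting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of the potential automorphy theorem of Allen, Calegari, Caraiani, Gee, Helm, Le Hung, Newton, Scholze, Taylor and Thorne, and of the Fontaine–Laffaille automorphy lifting theorem behind it. The new step is a congruence between torsion classes for $\mathrm{GL}_n$ and square-integrable forms on $U(n,n)$, with prescribed weight and prescribed level at one place. It treats all cohomological degrees at once, and gives local-global compatibility both at $p$ and away from $p$.

## 1. Introduction

This paper gives a shorter proof of the main theorem of [ACC]. That theorem rests on the method of Calegari and Geraghty [CG], and the principal difficulty is local-global compatibility for the Galois representations of [Sch]. Away from $p$, it is proved in [ACC, §3] by following ramified Hecke operators through Scholze's construction; see [MT, Hev] for extensions. At $p$, it is proved in [ACC, §4] by degree shifting, which moves one cohomological degree after another into the middle degree of a unitary Shimura variety. The later papers [A, CN, AHTW] prove more, by elaborating that argument. We replace both arguments by the single one of §3.

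The result is the following. The terminology is recalled in §5.1.

**Theorem 1.0.1.** *Let $F/F_0$ be a finite Galois extension of CM fields, $F_0^{\rm avoid}/F$ a finite Galois extension, and $\mathcal L_0$ a finite set of primes. For $i$ in a finite set, let $m_i\ge1$ and let $\mathcal R_i$ be a strongly irreducible very weakly compatible system of rank $2$ over $F$, with Hodge–Tate numbers $\{0,1\}$ and no bad place above $\mathcal L_0$.*

*Then there are a finite set $\mathcal L\supset\mathcal L_0$ and a finite CM extension $F^{\rm suff}/F$, Galois over $F_0$, unramified above $\mathcal L$ and linearly disjoint from $F_0^{\rm avoid}$ over $F$, with the following property. If $F'/F$ is a finite CM extension containing $F^{\rm suff}$ and unramified above $\mathcal L$, then each $\mathrm{Sym}^{m_i}\mathcal R_i|_{G_{F'}}$ is automorphic, and the automorphic representation is unramified above $\mathcal L_0$.*

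This contains [ACC, Theorem 7.1.11]: the field $F^{\rm avoid}$ of that statement can be taken to be $F_0^{\rm avoid}$. We also recover the two principal applications.

**Corollary 1.0.2.** *Let $F$ be a CM field.*

1. *Every non-CM elliptic curve over $F$ has potentially automorphic symmetric powers and satisfies the Sato–Tate conjecture.*
2. *Every cuspidal automorphic representation of $\mathrm{GL}_2(\mathbf A_F)$ of weight $0$ is tempered at all finite places.*

On the way we prove the lifting theorem [ACC, Theorem 6.1.1], without its hypotheses that $p>n^2$ and that the residual image contain a suitable scalar (Theorem 4.1.1). We do not treat the ordinary lifting theorem of [ACC], which Theorem 1.0.1 does not need.

### 1.1. An overview of the argument

Put $f=[F^+:\mathbf Q]$ and $d=n^2f$. The locally symmetric space $\widetilde X$ of $U(n,n)$ has dimension $2d$, and its boundary contains a torus bundle over the locally symmetric space $X$ of $\mathrm{GL}_n$. After localization at a generic maximal ideal, $H^i(\widetilde X)$ vanishes for $i<d$ and $H^i_c(\widetilde X)$ vanishes for $i>d$, by [CS].

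Fix the level at one $p$-adic place $v$ and shrink it everywhere else. In the limit, with coefficients modulo $p^m$, only $n^2[F_v:\mathbf Q_p]$ directions of the torus contribute to cohomology. By Chevalley's theorem the units of $F$ contribute nothing, and the rest of $X$ has dimension $d-f$. So if
$$n^2[F_v:\mathbf Q_p]<f,$$
which a soluble base change ensures, then the boundary has no cohomology in degrees $\ge d$ in the limit. It follows that every class on $\widetilde X$ modulo $p^m$ either dies or becomes the reduction of an interior class of degree $d$.

Thus the Hecke action on $\widetilde X$, on its boundary, and on $X$ is controlled in every degree by square-integrable forms whose weight and level at $v$ are unchanged. Kostant's theorem, changes of weight, the Eisenstein cohomology of $U(n,n)$ and induction on the degree are no longer needed. The same reasoning applies at $v\nmid p$, where it determines the action of inertia without ramified Hecke operators on $U(n,n)$.

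In §4 we arrange the patching so that this information suffices. We patch over the symmetric functions of the diamond operators, and we patch one complex rather than a congruent pair. In §5 we switch primes using a modular curve with projective level structure.

Much is borrowed. The overall strategy is that of [ACC]. So are the ideas of deepening the level at the other $p$-adic places, of transferring the Fontaine–Laffaille condition through the image of a group algebra, and of running Ihara avoidance [Ta] with Euler characteristics, which builds on [KT]. The units, Chevalley's theorem and the vanishing of unipotent cohomology in a tower appear in [ACC, §5.4], as tools for shifting degrees. Lifting classes at infinite level and then descending is Scholze's method [Sch]; see [IM] for a related use of completed cohomology in the middle degree. Separating two summands by a twist goes back to [HLTT, Sch]. The final use of purity follows [BCGNT].

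We quote no result of [ACC]. One input is substantially later than that paper: we start the change of prime from symmetric power functoriality over totally real fields [NT], where [ACC] starts from the Dwork family method of [BLGGT]. This input concerns only self-dual representations, and §§2–4 do not use it.

### 1.2. Notation

CM fields may be totally real, and $c$ is complex conjugation. Frobenius elements are geometric, and correspond to uniformizers under class field theory. The cyclotomic character $\epsilon$ has Hodge–Tate number $-1$. We write $k(v)$ for the residue field at $v$, $q_v$ for its order, and $\mathrm{rec}^T(\pi)=\mathrm{rec}(\pi\otimes|\det|^{(1-n)/2})$.

We fix $\iota:\overline{\mathbf Q}_p\cong\mathbf C$ and a sufficiently large finite extension $E/\mathbf Q_p$, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. A weight is a tuple $\lambda=(\lambda_{\tau,1}\ge\dots\ge\lambda_{\tau,n})_{\tau:F\to E}$ of integers. An automorphic representation has weight $\lambda$ if its infinitesimal character is that of the dual of the algebraic representation of highest weight $\lambda$.

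A representation $\bar r:G_F\to\mathrm{GL}_n(k)$ is *decomposed generic* if some prime $\ell\ne p$ splits completely in $F$ and, for every $w|\ell$, $\bar r$ is unramified at $w$ with Frobenius eigenvalues satisfying $\alpha_i\ne\ell\alpha_j$ for $i\ne j$. By Chebotarev there are then infinitely many such $\ell$.

An absolutely irreducible subgroup $H\subset\mathrm{GL}_n(k)$ is *enormous* if it has no non-trivial quotient of $p$-power order, $H^0(H,\mathrm{ad}^0)=H^1(H,\mathrm{ad}^0)=0$, and every simple submodule of $\mathrm{ad}^0$ contains a non-zero vector fixed by a regular semisimple element of $H$. Both notions are unchanged by twisting.

## 2. Preliminaries on locally symmetric spaces and Galois representations

### 2.1. Groups and Hecke algebras

In §§2–3, $F$ is imaginary, $n\ge2$, $f=[F^+:\mathbf Q]>1$ and $d=n^2f$. Call a rational prime *good* if it splits in an imaginary quadratic subfield of $F$. We assume that $p>2n$ is good and unramified in $F$.

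Let $\widetilde G/\mathcal O_{F^+}$ be the unitary group of $\left(\begin{smallmatrix}0&\Psi\\-\Psi&0\end{smallmatrix}\right)$, where $\Psi$ is the antidiagonal $n\times n$ matrix of ones. Let $P=GU$ be its block upper triangular parabolic. The lower right block identifies $G$ with $\mathrm{Res}_{F/F^+}\mathrm{GL}_n$, and $U$ is a vector group of dimension $n^2$. A place $v$ of $F$ split over $\bar v$ identifies $\widetilde G(F^+_{\bar v})$ with $\mathrm{GL}_{2n}(F_v)$.

A *level* is an open subgroup of the integral adelic points which is a product of local factors. Levels $K$ and $\widetilde K$ give locally symmetric spaces $X_K$ and $\widetilde X_{\widetilde K}$, of dimensions $d-1$ and $2d$. Continuous representations of the level give local systems. We write $H_!$ for the image of $H_c$ in $H$.

The level $\widetilde K$ is always neat. The level $K$ need not be, and we use orbifold cohomology. Since $[F(\zeta_p):F]>n$, the group $\mathrm{GL}_n(F)$ has no element of order $p$. So cohomology with coefficients in $\mathcal O$-modules lies in degrees $[0,d-1]$. For coefficients finite free over an $\mathcal O$-algebra, the Borel–Serre compactification shows that $R\Gamma(X_K,-)$ is perfect and commutes with extension of scalars.

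The letter $S$ denotes a finite set of rational primes. It contains $p$, the primes ramified in $F$, and those where the level is not maximal or acts non-trivially on the coefficients. Let $\mathbf T^S$ be the spherical Hecke algebra of $G$ over $\mathcal O$ outside $S$. Let $\widetilde{\mathbf T}^S$ be that of $\widetilde G$ at the good primes outside $S$.

The Hecke polynomial at $v$ is the polynomial which specializes to the characteristic polynomial of Frobenius on $\mathrm{rec}^T$. A continuous Galois representation, unramified almost everywhere, is *attached* to a homomorphism out of a Hecke algebra if its Frobenius polynomials are the images of the Hecke polynomials. There is an unnormalized Satake map $\mathrm{Sat}:\widetilde{\mathbf T}^S\to\mathbf T^S$. If $\rho$ is attached to $\phi$, then
$$\rho\oplus\rho^{c,\vee}\epsilon^{1-2n}\quad\text{is attached to}\quad\phi\circ\mathrm{Sat} \tag{2.1.1}$$
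by [NT16, Proposition-Definition 5.3].

Let $\mathcal V_\lambda$ be the dual Weyl module over $\mathcal O$ of highest weight $\lambda$, on which the level acts at $p$. If $\lambda_{\tau,1}+\lambda_{\tau c,1}\le0$ for all $\tau$, then
$$\widetilde\lambda_\tau=(-\lambda_{\tau c,n},\dots,-\lambda_{\tau c,1},\lambda_{\tau,1},\dots,\lambda_{\tau,n})$$
is dominant for $\widetilde G$. Its dual Weyl module $\widetilde{\mathcal V}_\lambda$ contains $\mathcal V_\lambda$ as a $U$-fixed, $G$-equivariant direct summand [NT16, Corollary 2.11].

### 2.2. Galois representations and vanishing theorems

**Theorem 2.2.1** ([HLTT, Va]). *Let $\pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}_n$ over any CM field. There is a semisimple Galois representation $r_\iota(\pi)$ whose Weil–Deligne representation at each $v\nmid p$ has the same semisimplification as $\mathrm{rec}^T(\pi_v)$. It is unramified at $v\nmid p$ if $\pi_v$ is.*

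We use soluble base change in its usual form. Let $F_1/F$ be a soluble extension of CM fields, and suppose that $\rho|_{G_{F_1}}$ is irreducible. Then $\rho$ is of the form $r_\iota(\pi)$ if and only if $\rho|_{G_{F_1}}$ is, and weights and local parameters correspond by restriction. For an extension of prime degree this follows from [AC, Chapter 3, Theorems 4.2 and 5.1], because two extensions of $\rho|_{G_{F_1}}$ differ by a character.

**Theorem 2.2.2** ([Sch, Theorems 4.3.1 and 5.4.1]; see also [NT16, Theorems 1.1 and 5.7]).

1. *Every maximal ideal in the mod $p$ cohomology of a locally symmetric space for $\mathrm{GL}_a/F$ or $U(a,a)$ has an attached semisimple representation.*
2. *Let $\mathfrak m\subset\mathbf T^S$ be non-Eisenstein, meaning that its attached representation is absolutely irreducible. Let $T$ be the image of $\mathbf T^S$ in $\mathrm{End}\,H^*(X_K,\mathcal V_\lambda)_{\mathfrak m}$. There is an attached representation $G_F\to\mathrm{GL}_n(T/J)$, unramified outside $S$, where $J^{N_0}=0$ and $N_0$ depends only on $n$ and $f$.*

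Non-neat levels reduce to neat ones by the Hochschild–Serre spectral sequence, applied at each of two auxiliary primes.

**Theorem 2.2.3** ([Sh, Ca]; see also [HLTT, Corollary 1.3]). *The space $\varinjlim_{\widetilde K}H^d_!(\widetilde X_{\widetilde K},\widetilde{\mathcal V}_\lambda)\otimes\overline{\mathbf Q}_p$ is a direct sum of irreducible representations $\widetilde\pi$. For each one there is a $2n$-dimensional representation $r(\widetilde\pi)$ of $G_F$, unramified almost everywhere and de Rham with $\tau$-Hodge–Tate numbers $\widetilde\lambda_{\tau,i}+2n-i$. At every place $v$ of good residue characteristic, including $v|p$, its Frobenius-semisimplified Weil–Deligne representation is $\mathrm{rec}^T(\widetilde\pi_v)$.*

The references concern discrete automorphic representations of the similitude group. They apply because interior cohomology is square-integrable, and $\widetilde X_{\widetilde K}$ is open and closed in the space of the similitude group [CS, Lemma 2.1.1].

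Call a maximal ideal $\widetilde{\mathfrak m}\subset\widetilde{\mathbf T}^S$ *generic* if it has an attached representation $\bar r$ which is decomposed generic and is a sum of two absolutely irreducible $n$-dimensional representations. We keep the name $\widetilde{\mathfrak m}$ when $S$ grows. The involution $t\mapsto t^*$ inverting double cosets is the adjoint for Poincaré duality. It replaces $\bar r$ by $\bar r^\vee\epsilon^{1-2n}$, so it preserves genericity.

**Theorem 2.2.4** ([CS, Theorem 1.1]). *If $\widetilde{\mathfrak m}$ is generic, then $H^i(\widetilde X_{\widetilde K},k)_{\widetilde{\mathfrak m}}=0$ for $i<d$, and $H^i_c(\widetilde X_{\widetilde K},k)_{\widetilde{\mathfrak m}}=0$ for $i>d$.*

By Hochschild–Serre and duality, the same holds for every finite coefficient module, and hence for every lattice $\mathcal V$. In particular $H^d(\widetilde X_{\widetilde K},\mathcal V)_{\widetilde{\mathfrak m}}$ is torsion-free.

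Put $q_0=fn(n-1)/2$ and $l_0=nf-1$.

**Lemma 2.2.5.** *Let $\mathfrak m$ be non-Eisenstein, with attached representation $\bar\rho$. Then $H^*(X_K,\mathcal V_\lambda)_{\mathfrak m}[1/p]$ is a semisimple $\mathbf T^S$-module concentrated in degrees $[q_0,q_0+l_0]$. Its eigensystems are those of the cuspidal $\pi$ of weight $\lambda$ with $\pi^K\neq0$ and $\overline{r_\iota(\pi)}\cong\bar\rho$.*

*Proof.* By [FS, §2.2 and Proposition 3.3], the cohomology is the sum of its cuspidal part and a part whose eigensystems are induced from regular algebraic cusp forms on proper Levi subgroups. By Theorem 2.2.1 the latter have reducible Galois representations, so they vanish at $\mathfrak m$. The cuspidal part is computed by [Cl, Lemme 3.14]. ∎

### 2.3. Boundary cohomology

Let $\widetilde X^Q_{\widetilde K}$ be the stratum of the Borel–Serre boundary $\partial\widetilde X_{\widetilde K}$ belonging to a proper standard parabolic $Q$.

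**Lemma 2.3.1.** *If $\widetilde{\mathfrak m}$ is generic and $W$ is a finite coefficient module, then restriction is an isomorphism $H^*(\partial\widetilde X_{\widetilde K},W)_{\widetilde{\mathfrak m}}\cong H^*(\widetilde X^P_{\widetilde K},W)_{\widetilde{\mathfrak m}}$.*

*Proof.* The closures of the strata with $Q$ maximal cover the boundary. Their intersections are the closures of the other strata, and each closure is homotopy equivalent to its stratum. By Mayer–Vietoris it suffices to show that $H^*(\widetilde X^Q_{\widetilde K},W)_{\widetilde{\mathfrak m}}=0$ for $Q\ne P$.

Write the Levi quotient of $Q$ as $M=\mathrm{GL}_{n_1}\times\dots\times\mathrm{GL}_{n_s}\times U(a,a)$. By the Iwasawa decomposition outside $S$, the stratum is a finite union of nilmanifold bundles over locally symmetric spaces for $M$. Apply the Leray spectral sequence, and then Hochschild–Serre to trivialize the finite local systems which appear. As in the proof of [NT16, Theorem 4.2], this shows that each maximal ideal in the support is pulled back, by the Satake map, from the mod $p$ cohomology of $M$.

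By the Künneth formula and Theorem 2.2.2(1), its attached representation is a sum of representations of dimensions $n_1,n_1,\dots,n_s,n_s,2a$. If $Q\ne P$, at least three of these are non-zero. So the ideal is not $\widetilde{\mathfrak m}$. ∎

From now on coefficient modules may carry a commuting action of a finite local $\mathcal O$-algebra $\Lambda$.

**Lemma 2.3.2.** *Suppose that $\widetilde K\cap P=K\ltimes(\widetilde K\cap U)$. Let $W\subset\widetilde W$ be a $K$-equivariant direct summand fixed by $\widetilde K\cap U$. If $t\in\widetilde{\mathbf T}^S\otimes\Lambda$ kills $H^*(\widetilde X^P_{\widetilde K},\widetilde W)_{\widetilde{\mathfrak m}}$, then $\mathrm{Sat}(t)$ kills $H^*(X_K,W)_{\widetilde{\mathfrak m}}$.*

*Proof.* The space $X^P$ of $P$ at level $\widetilde K\cap P$ is open and closed in $\widetilde X^P_{\widetilde K}$, and is a torus bundle over $X_K$. Restriction and pullback give maps
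$$H^*(\widetilde X^P_{\widetilde K},\widetilde W)\twoheadrightarrow H^*(X^P,\widetilde W)\hookleftarrow H^*(X_K,W).$$
The second is injective because the zero section and the projection $\widetilde W\to W$ give a left inverse. The two maps are equivariant for restriction of Hecke operators to $P$ and for integration along $U$ [NT16, §§2.2 and 3.1]. The composite of these operations is $\mathrm{Sat}$. ∎

## 3. Local-global compatibility

### 3.1. Statements

**Hypothesis 3.1.1.** In addition to the assumptions of §2.1:

1. Every prime in $S$ is good.
2. $n^2[F_v:\mathbf Q_p]<f$ for all $v|p$.
3. $\lambda_{\tau,1}+\lambda_{\tau c,1}\le0$ and $-\lambda_{\tau,n}-\lambda_{\tau c,n}<p-2n$ for all $\tau$.
4. $R$ is a set of places above $S\setminus\{p\}$, and $k(v)^\times$ is not a $p$-group for $v\in R$. The level $K$ is the standard Iwahori subgroup at $R$ and maximal elsewhere.
5. $\mathfrak m\subset\mathbf T^S$ has an attached representation $\bar\rho:G_F\to\mathrm{GL}_n(k)$ which is absolutely irreducible, decomposed generic and unramified outside $p$.

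Let $\Delta_R$ be the maximal $p$-quotient of $\prod_{v\in R}(k(v)^\times)^n$, and put $\Lambda=\mathcal O[\Delta_R]$. The diagonal entries define a character $\chi:K\to\Lambda^\times$. We view its components as tame characters $\chi_{v,i}:I_{F_v}\to\Lambda^\times$, with $\chi_{v,i}=1$ for $v\notin R$. Put $\mathcal V=\mathcal V_\lambda\otimes\Lambda(\chi^{-1})$. For $v\nmid p$, let $\sigma_v\in I_{F_v}$ lift a topological generator of tame inertia.

For $v|p$, call an $\mathcal O[G_{F_v}]$-module of finite length *Fontaine–Laffaille* if it comes from a Fontaine–Laffaille module with $\tau$-weights in $[\lambda_{\tau,n},\lambda_{\tau,n}+p-2]$. A profinite module is Fontaine–Laffaille if its finite quotients are. The condition is stable under subquotients and finite sums. A lattice satisfies it exactly when it is crystalline with Hodge–Tate numbers in these intervals. See [FL] and [CHT, §2.4.1], after a twist by a crystalline character.

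**Theorem 3.1.2.** *Assume Hypothesis 3.1.1. Let $T$ be the image of $\mathbf T^S\otimes\Lambda$ in the endomorphisms of $H=H^*(X_K,\mathcal V)_{\mathfrak m}$. There are an ideal $J\subset T$ with $J^\delta=0$, where $\delta$ depends only on $n$, $f$ and $\#S$, and an attached representation $\rho:G_F\to\mathrm{GL}_n(T/J)$ such that:*

- *(a) $\rho$ is Fontaine–Laffaille at every $v|p$;*
- *(b) $\rho$ is unramified at every $v\nmid p$ outside $R$;*
- *(c) for $v\in R$, the characteristic polynomial of $\rho(\sigma_v)$ is $\prod_i(X-\chi_{v,i}(\sigma_v))$.*

### 3.2. The boundary in a tower

Until the end of §3.3 we assume only Hypothesis 3.1.1(2). Fix a level $\widetilde K$ and any finite place $\bar v$ of $F^+$. Let $\mathcal K$ be the directed set of levels $\widetilde K'$ which are normal in $\widetilde K$ and satisfy $\widetilde K'_{\bar v}=\widetilde K_{\bar v}$.

**Lemma 3.2.1.** *For any finite $\mathcal O[\widetilde K]$-module $W$ and any $i\ge d$,*
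$$\varinjlim_{\widetilde K'\in\mathcal K}H^i(\widetilde X^P_{\widetilde K'},W)=0.$$

*Proof.* The space $\widetilde X^P_{\widetilde K}$ has finitely many components. Each is a classifying space of a group $P(F^+)\cap g\widetilde Kg^{-1}$. By normality, every component above it at level $\widetilde K'$ is a classifying space of $\Gamma=P(F^+)\cap g\widetilde K'g^{-1}$. So we must show that $\varinjlim H^i(\Gamma,W)=0$ as $\widetilde K'$ shrinks.

Consider the filtration $\Gamma_U\subset\Gamma_1\subset\Gamma$, where $\Gamma_U=\Gamma\cap U$, and $\Gamma_1$ is the kernel of the determinant $\Gamma\to\mathrm{GL}_n(F)\to F^\times$. We shall use the following fact. If $L$ runs through a directed family of finite index subgroups of a lattice, and $M$ is a finite module, then
$$\varinjlim H^a(L,M)=H^a_{\rm cts}\Big(\bigcap\widehat L,\,M\Big). \tag{3.2.2}$$
Indeed, a lattice and its profinite completion have the same cohomology with finite coefficients.

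The completion of $\Gamma_U$ is $U(\mathbf A_{F^+}^\infty)\cap g\widetilde K'g^{-1}$. The intersection of these groups is a lattice in $U(F^+_{\bar v})$. Its $p$-cohomological dimension is $n^2[F^+_{\bar v}:\mathbf Q_p]$ if $\bar v|p$, and $0$ otherwise. Thus $\varinjlim H^a(\Gamma_U,W)=0$ for $a\ge f$.

The group $\Gamma_1/\Gamma_U$ is discrete in $\mathrm{SL}_n(\mathbf C)^f$, and is torsion-free by neatness. Its cohomological dimension is therefore at most $(n^2-1)f=d-f$. The limit of the Hochschild–Serre spectral sequences gives
$$\varinjlim H^j(\Gamma_1,W)=0\qquad(j\ge d).$$

Finally, $\Gamma/\Gamma_1$ is a torsion-free subgroup of $\mathcal O_F^\times$. By Chevalley's theorem [Ch], every finite index subgroup of $\mathcal O_F^\times$ contains a congruence subgroup of level prime to $\bar v$. So the completions of the groups $\Gamma/\Gamma_1$ have trivial intersection. The modules $H^j(\Gamma_1,W)$ are finite, since $\Gamma_1$ is arithmetic. Hence (3.2.2) gives
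$$\varinjlim H^a\big(\Gamma/\Gamma_1,H^j(\Gamma_1,W)\big)=0\qquad(a>0).$$
A second application of Hochschild–Serre finishes the proof. ∎

### 3.3. Congruences to interior cohomology

**Proposition 3.3.1.** *Let $\widetilde{\mathfrak m}$ be generic, let $\widetilde{\mathcal V}$ be a $\Lambda[\widetilde K]$-module which is finite free over $\mathcal O$, and let $m\ge1$. There are $\widetilde K'\in\mathcal K$ and $S'\supset S$ such that the annihilator $I\subset\widetilde{\mathbf T}^{S'}\otimes\Lambda$ of $H^d_!(\widetilde X_{\widetilde K'},\widetilde{\mathcal V})[1/p]$ satisfies*
$$I^{4d+2}\,H^*(\widetilde X^P_{\widetilde K},\widetilde{\mathcal V}/\varpi^m)_{\widetilde{\mathfrak m}}=0.$$

*Proof.* Put $W=\widetilde{\mathcal V}/\varpi^m$. Cohomology groups at a fixed level are finite. So Lemma 3.2.1 gives a chain
$$\widetilde K=\widetilde K_0\supset\widetilde K_1\supset\dots\supset\widetilde K_{2d+1}=\widetilde K'$$
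in $\mathcal K$ such that pullback along each step kills $H^{\ge d}(\widetilde X^P,W)$ and $H^{\ge d}(\widetilde X^P,W^\vee)$. Let $S'$ contain $S$ and the primes where $\widetilde K'$ differs from $\widetilde K$. Write $\widetilde X_j$ for the space of level $\widetilde K_j$, and localize all cohomology at $\widetilde{\mathfrak m}$.

We claim that $I$ kills the image of
$$H^b(\widetilde X_j,W)\longrightarrow H^b(\widetilde X_{j+1},W) \tag{3.3.2}$$
for every $b$. For $b<d$ the source is zero. For $b\ge d$, a class in the image vanishes on the boundary, by Lemma 2.3.1 and the choice of the chain. It therefore comes from $H^b_c(\widetilde X_{j+1},W)$, which is zero if $b>d$.

If $b=d$, the vanishing of $H^{d+1}_c(\widetilde X_{j+1},\widetilde{\mathcal V})$ shows that our class is the reduction of an element of $H^d_!(\widetilde X_{j+1},\widetilde{\mathcal V})$. This group is torsion-free, so it embeds in $H^d_!(\widetilde X_{\widetilde K'},\widetilde{\mathcal V})[1/p]$. The claim follows.

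Now consider the spectral sequences
$$H^a\big(\widetilde K/\widetilde K_j,H^b(\widetilde X_j,W)\big)\Longrightarrow H^{a+b}(\widetilde X_0,W),$$
and let $\mathrm{Fil}_j^\bullet$ be the resulting filtration on the abutment. Pullback maps the $j$-th spectral sequence to the next, and is the identity on the abutment. By the claim, its composite with any $t\in I$ is zero on $E_2$. Thus $I\cdot\mathrm{Fil}^a_j\subset\mathrm{Fil}^{a+1}_{j+1}$. Since $\widetilde X_0$ has dimension $2d$, the ideal $I^{2d+1}$ kills $H^*(\widetilde X_0,W)$.

By Poincaré duality, $I^*$ is the annihilator of $H^d_!(\widetilde X_{\widetilde K'},\widetilde{\mathcal V}^\vee)[1/p]$. Apply the preceding argument to $\widetilde{\mathcal V}^\vee$ and $\widetilde{\mathfrak m}^*$, and dualize. We find that $I^{2d+1}$ also kills $H^*_c(\widetilde X_0,W)$. The long exact sequence of the boundary and Lemma 2.3.1 give the result. ∎

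### 3.4. The end of the proof

*Proof of Theorem 3.1.2.* By Shapiro's lemma, $H$ is cohomology with coefficients $\mathcal V_\lambda$ at level $\ker\chi$. So Theorem 2.2.2 gives $\rho$ over $T/J_0$, unramified outside $S$, with $J_0^{N_0}=0$.

Fix a place $v$ above $S$. The condition to be proved at $v$ passes to quotients, subrings, finite products and inverse limits of coefficient rings. Hence there is a smallest ideal $J_v\supset J_0$ modulo which it holds, and we are free to enlarge $\mathcal O$. We shall bound the exponent of $J_v$ in terms of $n$ and $f$. The theorem then follows with $J=\sum_vJ_v$.

*Step 1: a twist.* Say that we are in the *Iwahori case* if $v$ or $v^c$ lies in $R$. Let $\ell\notin S$ be a decomposed generic prime for $\bar\rho$. By [CHT, Lemma 4.1.1], there is a character $\psi$ of $G_F$, of finite order prime to $p$, with the following local components.

- It is trivial above $p$ and at $v^c$.
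- At $v$ it is tame and ramified in the Iwahori case, as Hypothesis 3.1.1(4) permits. Otherwise it is trivial at $v$.
- Above $\ell$ it is unramified, and sends every Frobenius element to a chosen root of unity $\zeta$ of order prime to $p$.

Put $\rho_1=\rho\otimes\psi$ and $\rho_2=\rho_1^{c,\vee}\epsilon^{1-2n}$. At $w|\ell$, the ratio of an eigenvalue of $\bar\rho_1$ to one of $\bar\rho_2$ is $\zeta^2$ times a constant. Choose $\zeta$ so that no such ratio is $1$ or $\ell^{\pm1}$. Then $\bar\rho_1\not\cong\bar\rho_2$, and $\bar\rho_1\oplus\bar\rho_2$ is attached to a generic ideal $\widetilde{\mathfrak m}$.

Put $\theta=\chi\cdot(\psi\circ\det):K\to\Lambda^\times$. Multiplication by $\psi\circ\det$ identifies $H$ with a summand of $H^*(X_K,\mathcal V_\lambda\otimes\Lambda(\theta^{-1}))$. The representation attached to this new Hecke action is $\rho_1$.

*Step 2: the congruence.* Let $K^\circ\subset K$ be the principal congruence subgroup of level an odd prime outside $S$. Define $\widetilde K$ as follows.

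- In the Iwahori case, $\widetilde K_{\bar v}$ is the parahoric subgroup of elements congruent modulo $\bar v$ to an element of $K_{\bar v}U(\mathcal O_{F^+_{\bar v}})$.
- Where $K^\circ$ is maximal and $\theta$ is trivial, $\widetilde K$ is maximal. This includes all $p$-adic places, and includes $\bar v$ outside the Iwahori case.
- At each remaining place, $\widetilde K$ is the product of $K^\circ$ and a sufficiently deep principal congruence subgroup.

Then $\widetilde K$ is neat, $\widetilde K\cap P=K^\circ\ltimes(\widetilde K\cap U)$, and $\theta$ extends to a character of $\widetilde K$ trivial on $\widetilde K\cap U$. Fix $m\ge 1$, and apply Proposition 3.3.1 to $\widetilde{\mathcal V}_\lambda\otimes\Lambda(\theta^{-1})$. We obtain $\widetilde K'$, $S'$ and $I$.

The Satake map and the twist give a homomorphism $\phi:\widetilde{\mathbf T}^{S'}\otimes\Lambda\to T$. By Lemma 2.3.2, and Hochschild–Serre for $K/K^\circ$, the ideal $\phi(I)^{N_1}$ kills $H^*(X_K,\mathcal V/\varpi^m)_{\mathfrak m}$, where $N_1=d(4d+2)$. In particular it kills $H/\varpi^m$. Put
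$$A=T/(J_0,\phi(I)).$$
We shall show that $\rho$ satisfies the condition at $v$ over $A$. Then $J_v\subset(J_0,\phi(I))$, so $J_v^{N_0+N_1}$ kills $H/\varpi^m$. As $m$ is arbitrary, this gives $J_v^{N_0+N_1}=0$.

*Step 3: from dimension $2n$ to dimension $n$.* Put $\widetilde A=(\widetilde{\mathbf T}^{S'}\otimes\Lambda)/I$. Consider the finitely many pairs $(\widetilde\pi,\xi)$, with $\widetilde\pi$ as in Theorem 2.2.3 and $\xi:\Lambda\to\overline{\mathbf Q}_p$, for which $\widetilde K'$ acts on some non-zero vector of $\widetilde\pi$ by $\xi\circ\theta$. They give an embedding $\widetilde A\subset\prod\overline{\mathbf Q}_p$.

Let $r=\prod r(\widetilde\pi)$. By Chebotarev and (2.1.1), the characteristic polynomials of $r$ have coefficients in $\widetilde A$. The map $\phi:\widetilde A\to A$ carries them to those of $\rho_1\oplus\rho_2$.

Let $B$ be the image of $\widetilde A[G_F]$ in $\prod M_{2n}(\overline{\mathbf Q}_p)$. We claim that
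$$\rho_1:\widetilde A[G_F]\to M_n(A)\quad\text{factors through }B. \tag{3.4.1}$$
If $r(b)=0$, then $\operatorname{tr}\rho_1(bg)+\operatorname{tr}\rho_2(bg)=0$ for all $g\in A[G_F]$. The map $A[G_F]\to M_n(A)\times M_n(A)$ is onto, by Nakayama's lemma, because $\bar\rho_1$ and $\bar\rho_2$ are absolutely irreducible and distinct. So $\rho_1(b)=0$, as claimed.

Suppose that $v|p$. Each $r(\widetilde\pi)$ is crystalline at $v$, with $\tau$-Hodge–Tate numbers in $[\lambda_{\tau,n},\,2n-1-\lambda_{\tau c,n}]$. By Hypothesis 3.1.1(3), the lattice $B$ is Fontaine–Laffaille. By (3.4.1), $\rho_1$ is a quotient of a finite sum of copies of $B$. This proves (a).

If $v\nmid p$ and we are not in the Iwahori case, then $r$ is unramified at $v$, and (3.4.1) proves (b).

*Step 4: the Iwahori case.* Put $\eta_i(\sigma)=\chi_{v^c,i}(\sigma^c)^{-1}$ for $\sigma\in I_{F_v}$, and fix a pair $(\widetilde\pi,\xi)$. Vectors fixed by the pro-unipotent radical of a parahoric subgroup inject into the corresponding Jacquet module [MP, Proposition 6.7]. So the normalized Jacquet module of $\widetilde\pi_v$ along $P$ has a constituent $\pi_2\otimes\pi_1$ containing a $\xi\theta$-eigenvector for $K_{\bar v}$.

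The same fact for Iwahori subgroups shows that $\pi_1$ and $\pi_2$ are constituents of tame principal series, with inertial characters $\psi\,\xi\chi_{v,i}$ and $\xi\eta_i$ respectively. These two families are disjoint, since they reduce to $\bar\psi\neq1$ and to $1$. By [Ze, §8] and the geometric lemma, $\widetilde\pi_v$ is the irreducible induced representation $\pi_2\times\pi_1$. Its parameter is the sum of those of $\pi_1$ and $\pi_2$.

Put $h(X)=\prod_i(X-\eta_i(\sigma_v))\in\Lambda[X]$. We have shown that, over $A$,
$$\det(X-\rho_1(\sigma_v))\det(X-\rho_2(\sigma_v))=\prod_i\big(X-\psi\chi_{v,i}(\sigma_v)\big)\cdot h(X).$$
Since $\bar\rho$ is unramified at $v$ and $v^c$, the two factors on each side reduce to the coprime polynomials $(X-\bar\psi(\sigma_v))^n$ and $(X-1)^n$. The uniqueness in Hensel's lemma gives (c).

If $v\notin R$, then $\pi_1\otimes\psi^{-1}$ is spherical. So inertia acts on the corresponding summand of $r(\widetilde\pi)$ by the scalar $\psi$, and therefore
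$$\big(r(\sigma_v)-\psi(\sigma_v)\big)\,h(r(\sigma_v))=0.$$
By (3.4.1) the same relation holds for $\rho_1$. The matrix $h(\rho_1(\sigma_v))$ is invertible, so $\rho(\sigma_v)=1$. The group $\rho(I_{F_v})$ is pro-$p$, hence topologically generated by $\rho(\sigma_v)$. This proves (b). ∎

## 4. An automorphy lifting theorem

### 4.1. Statement

**Theorem 4.1.1.** *Let $F$ be a CM field in which $p$ is unramified. Let $\rho:G_F\to\mathrm{GL}_n(\overline{\mathbf Q}_p)$ be continuous and unramified almost everywhere. Assume the following.*

1. *$\rho$ is crystalline above $p$, with $\tau$-Hodge–Tate numbers $\lambda_{\tau,i}+n-i$, where $\lambda$ is a weight such that $\lambda_{\tau,1}+\lambda_{\tau c,1}-\lambda_{\tau,n}-\lambda_{\tau c,n}<p-2n$ for all $\tau$.*
2. *$\bar\rho$ is decomposed generic, and $\bar\rho(G_{F(\zeta_p)})$ is enormous.*
3. *$\bar\rho\cong\overline{r_\iota(\pi)}$ for a cuspidal $\pi$ of weight $\lambda$ which is unramified above $p$.*

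*Then $\rho\cong r_\iota(\Pi)$ for a cuspidal $\Pi$ of weight $\lambda$. It is unramified above $p$, and at every place where both $\rho$ and $\pi$ are unramified.*

The case $n=1$ is class field theory, so let $n\ge2$. Until §4.5 we also assume Hypothesis 3.1.1, together with the following condition.

**Hypothesis 4.1.2.** The set $R$ consists of the places prime to $p$ where $\rho$ or $\pi$ is ramified, and $\pi^K\ne0$. For $v\in R$, we have $q_v\equiv1\bmod p$, the representation $\bar\rho|_{G_{F_v}}$ is trivial, and $\rho(I_{F_v})$ is unipotent.

### 4.2. Galois deformation theory

Put $\Sigma=R\cup\{v|p\}$ and $\Lambda_0=\mathcal O[\Delta_R]$. For a finite set $Q$ of places outside $\Sigma$, let $R_Q$ be the universal $\Lambda_0$-algebra for deformations of $\bar\rho$ which are unramified outside $\Sigma\cup Q$ and satisfy (a) and (c) of Theorem 3.1.2 at $\Sigma$. The determinant is not fixed.

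Adding framings at $\Sigma$ gives $R_Q[[y]]$, where $y$ denotes $n^2\#\Sigma-1$ variables. This is an algebra over $R^{\rm loc}$, the completed tensor product of the corresponding local lifting rings.

**Lemma 4.2.1.** *Put $q=h^1(G_{F,\Sigma},\mathrm{ad}\bar\rho(1))$. For each $N\ge1$ there is a set $Q_N$ of $q$ places of degree one, not above $S$, with the following properties.*

1. *For $v\in Q_N$, we have $q_v\equiv1\bmod p^N$, and $\bar\rho(\mathrm{Frob}_v)$ has distinct eigenvalues.*
2. *$R_{Q_N}[[y]]$ is a quotient of the power series ring $R_\infty$ in $nq-n^2f$ variables over $R^{\rm loc}$.*

*Proof.* This is the standard argument; compare [KT, §4]. The group $H=\bar\rho(G_{F(\zeta_{p^N})})$ equals $\bar\rho(G_{F(\zeta_p)})$, and $\mathrm{ad}=\mathrm{ad}^0\oplus k$. Let $L$ be the extension of $F(\zeta_{p^N})$ cut out by $\bar\rho$. We have $H^1(H,\mathrm{ad})=0$, $\mathrm{ad}^H=k$ and $\bar\epsilon\ne1$. So inflation-restriction gives $H^1(L/F,\mathrm{ad}\bar\rho(1))=0$.

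For a non-zero class $\kappa$, the span of $\kappa(G_L)$ is therefore a non-zero $H$-module. Some regular semisimple $h\in H$ fixes a non-zero vector in it. Hence some $\sigma\in G_{F(\zeta_{p^N})}$ lifting $h$ has $\kappa(\sigma)\notin(h-1)\mathrm{ad}$. By Chebotarev, $\kappa$ is locally non-zero at infinitely many places of degree one satisfying (1). We can thus choose $Q_N$ so that no non-zero class vanishes at all its places.

The Greenberg–Wiles formula now computes the dimension of the relative tangent space. Each place of $Q_N$ contributes $n$, each of the $f$ complex places contributes $-n^2$, and the dual terms vanish. ∎

For a character $\xi:\Delta_R\to\mathcal O^\times$, a superscript $\xi$ denotes specialization along $\xi$. Fix a character $\xi_0$ whose $n$ components at each $v\in R$ are distinct. This is possible as $p>n$.

At $v|p$ the lifting ring is formally smooth of relative dimension $n^2+[F_v:\mathbf Q_p]n(n-1)/2$ [CHT, §2.4.1]. The rings at $v\in R$ are described in [Ta, Proposition 3.1]. With [BLGHT, Lemma 3.3], these results give:

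**(4.2.2)** *Both $R_\infty^1$ and $R_\infty^{\xi_0}$ are equidimensional of dimension $nq+n^2\#\Sigma-l_0$, and their generic points have characteristic $0$. The scheme $\operatorname{Spec}R_\infty^{\xi_0}$ is irreducible. Each generic point of the common special fibre lies on a unique irreducible component of $\operatorname{Spec}R^1_\infty$.*

### 4.3. Ihara avoidance

The next proposition is a version of the argument of [ACC, §6.3].

**Proposition 4.3.1.** *Let $S^\circ_\infty$ be a power series ring over $\mathcal O$ of dimension $nq+n^2\#\Sigma$, with augmentation ideal $\mathfrak a$. Let $C$ be a bounded complex of finite free $S^\circ_\infty[\Delta_R]$-modules. Let $\mathcal B$ be a complete Noetherian local $S^\circ_\infty[\Delta_R]$-algebra acting on $C$ up to homotopy. Suppose that:*

1. *$\mathcal B/\mathfrak J\cong R_\infty$ as $\Lambda_0$-algebras, for an ideal $\mathfrak J$ some power of which acts as zero;*
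2. *$H^*(C^1/\mathfrak a)[1/p]$ is non-zero and lies in degrees $[q_0,q_0+l_0]$.*

*Then every prime $x$ of $R^1_\infty$ lying over $\mathfrak a$ is in the support of $H^*(C^1/\mathfrak a)[1/p]$.*

*Proof.* For $\xi\in\{1,\xi_0\}$, the $\mathcal B$-module $H^*(C^\xi)$ is finite over $S_\infty^\circ$ and supported on $\operatorname{Spec}R^\xi_\infty$. Its support in $\operatorname{Spec}S_\infty^\circ$ therefore has codimension at least $l_0$.

By (2), the localization $C^1_{\mathfrak a}$ is equivalent to a non-zero minimal complex in degrees $[q_0,q_0+l_0]$. Over a regular local ring, such a complex has cohomology of codimension at most $l_0$, and in the case of equality it has cohomology only in degree $q_0+l_0$ [CG, Lemma 6.2]. So equality holds here.

For a generic point $\eta$ of $\operatorname{Spec}R_\infty^\xi$, put
$$e(C^\xi,\eta)=\sum_i(-1)^i\operatorname{length}H^i(C^\xi)_\eta.$$
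Take a prime of height $l_0$, contained in $\mathfrak a$, in the support of $H^{q_0+l_0}(C^1)$. A prime $\eta_1$ of $\mathcal B$ in the support above it is a generic point of $\operatorname{Spec}R^1_\infty$, and $e(C^1,\eta_1)\ne0$.

The complex $\overline C=C^\xi/\varpi$ does not depend on $\xi$. Let $\bar\eta$ be a generic point of the special fibre. By (4.2.2), a unique generic point $\eta$ of $\operatorname{Spec}R_\infty^\xi$ specializes to it. The exact sequences
$$0\to H^i(C^\xi)/\varpi\to H^i(\overline C)\to H^{i+1}(C^\xi)[\varpi]\to0$$
and the length formula for one-dimensional local rings [Fu, Lemma A.2.7] give
$$e(\overline C,\bar\eta)=e(C^\xi,\eta)\cdot\operatorname{length}\big(\mathcal B_{\bar\eta}/(\eta,\varpi)\big).$$
The last factor is positive. Moreover every $\eta$ specializes to some $\bar\eta$, by equidimensionality.

Non-vanishing of $e$ thus passes from $\eta_1$ to one point $\bar\eta$, and then to the generic point of $\operatorname{Spec}R^{\xi_0}_\infty$. From there it passes to every $\bar\eta$, and then to every generic point of $\operatorname{Spec}R^1_\infty$. So $H^*(C^1)$ has full support.

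In particular $H^{q_0+l_0}(C^1)_x\ne0$. Since
$$H^{q_0+l_0}(C^1)_{\mathfrak a}/\mathfrak a=H^{q_0+l_0}(C^1/\mathfrak a)[1/p],$$
Nakayama's lemma finishes the proof. ∎

### 4.4. Patching

**Proposition 4.4.1.** *Under Hypotheses 3.1.1 and 4.1.2, we have $\rho\cong r_\iota(\Pi)$ for a cuspidal $\Pi$ of weight $\lambda$ with $\Pi^K\ne0$.*

*Proof.* *Step 1: finite level.* Let $C_0$ be a minimal complex of free $\mathcal O$-modules representing $R\Gamma(X_K,\mathcal V_\lambda)_{\mathfrak m}$.

We may take the places of $Q_N$ to have odd residue characteristic. Hypothesis 3.1.1 then holds for $R\cup Q_N$, after at most $q$ primes are added to $S$. Write $K_N$, $\Lambda_N$ and $\mathcal V_N$ for the corresponding objects.

Order the eigenvalues $\alpha_{v,i}$ of $\bar\rho(\mathrm{Frob}_v)$ for $v\in Q_N$. Let $U_{v,i}$ be the usual commuting operators, given by $\mathrm{diag}(\varpi_v1_i,1_{n-i})$. Let $C_N$ be a minimal complex of free $\Lambda_N$-modules representing the summand of $R\Gamma(X_{K_N},\mathcal V_N)_{\mathfrak m}$ on which every $U_{v,i}-\alpha_{v,1}\cdots\alpha_{v,i}$ is topologically nilpotent. The trace induces an isomorphism
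$$C_N\otimes_{\Lambda_N}\mathcal O\cong C_0. \tag{4.4.2}$$

We recall why, following [KT, Lemma 5.4]. It suffices to work modulo $\varpi$. As $q_v\equiv1\bmod p$, the Iwahori Hecke algebra is then $k[\mathbf Z^n\rtimes\mathfrak S_n]$, and the spherical vectors are the $\mathfrak S_n$-invariants. The character $(\alpha_{v,i})_i$ has trivial stabilizer. So averaging maps its generalized eigenspace isomorphically onto the generalized eigenspace of spherical vectors with Hecke polynomial $\prod_i(X-\alpha_{v,i})$. After localization at $\mathfrak m$ these are all the spherical vectors, by Theorem 2.2.2.

Let $T_N$ be the $\Lambda_N$-algebra generated by the unramified Hecke operators in the endomorphisms of $C_N$ up to homotopy. A product of $d$ endomorphisms which vanish on cohomology is zero [KT, Lemma 2.5]. So Theorem 3.1.2 gives a map
$$R_{Q_N}\to T_N/J_N,\qquad J_N^\delta=0,$$
with $\delta$ independent of $N$.

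*Step 2: diamond operators.* Number the places of $Q_N$ as $v_1,\dots,v_q$. Put $S_\infty=\mathcal O[[z_{j,i},y]]$, with $1\le j\le q$ and $1\le i\le n$. Sending $1+z_{j,i}$ to $\chi_{v_j,i}(\sigma_{v_j})$ gives surjections
$$S_\infty[\Delta_R]\twoheadrightarrow\Lambda_N[[y]],$$
whose kernels tend to zero.

Let $S^\circ_\infty\subset S_\infty$ be the power series ring in $y$ and the coefficients of the polynomials $\prod_i(X-z_{j,i})$. Then $S_\infty$ is finite free over $S_\infty^\circ$. Map $S^\circ_\infty$ to $R_{Q_N}[[y]]$ by sending the $j$-th polynomial to the characteristic polynomial of $\sigma_{v_j}-1$ in the universal deformation. By Theorem 3.1.2(c), the two resulting maps $S^\circ_\infty\to(T_N/J_N)[[y]]$ agree.

Write $R_\infty=\mathcal P/\mathfrak I$, where $\mathcal P=\Lambda_0[[x_1,\dots,x_s]]$. Using the surjections $\mathcal P\to R_\infty\to R_{Q_N}[[y]]$, lift the maps just constructed to homomorphisms
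$$a_N:\mathcal P\to T_N[[y]],\qquad b_N:S^\circ_\infty\to\mathcal P.$$
Then $J_N[[y]]$ contains $a_N(\mathfrak I)$ and all the elements $a_Nb_N(u)-u$, for $u\in S^\circ_\infty$.

Put $R_0=R_\emptyset^1$. Setting $y=0$ gives surjections $\gamma_N:\mathcal P\to R_0$, which kill $\mathfrak I$ and $b_N(\mathfrak a)$. By Lemma 2.2.5, nilpotent Hecke operators act as zero on $H^*(C_0)[1/p]$. Theorem 3.1.2 therefore makes this space an $R_0$-module. The action of $\mathcal P$ on it through $a_N$ and (4.4.2) is the action through $\gamma_N$.

*Step 3: the limit.* By (4.4.2), the ranks of the terms of $C_N$ do not depend on $N$. Choose bases lifting a fixed basis of $C_0$. Write the differential of $C_N[[y]]$, and chain maps representing the $a_N(x_i)$, as matrices, and lift their entries to $S_\infty[\Delta_R]$. All the rings involved are compact and metrizable. After passing to a subsequence, these matrices converge, and $b_N$ and $\gamma_N$ converge on the variables to maps $b$ and $\gamma$.

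We obtain a complex $C$ of finite free $S_\infty[\Delta_R]$-modules. Modulo any open ideal, it agrees with $C_N[[y]]$ for large $N$, and the action $a_N$ on it is eventually independent of $N$. By compactness, the ring of endomorphisms of $C$ up to homotopy is the inverse limit of the corresponding rings modulo open ideals. So $\mathcal P$ acts on $C$ up to homotopy, and hence so does $\mathcal B=\mathcal P\mathbin{\widehat\otimes}_{\mathcal O}S^\circ_\infty$.

Let $\mathfrak J\subset\mathcal B$ be generated by $\mathfrak I$ and the elements $b(u)-u$. Then $\mathcal B/\mathfrak J=R_\infty$. Each generator of $\mathfrak J$ is a limit of elements acting through $J_N[[y]]$, so $\mathfrak J^\delta$ acts as zero.

The map $\gamma$ induces a surjection $\mathcal B/\mathfrak J\to R_0$ which kills $\mathfrak a$. We have $C^1\otimes_{S_\infty}\mathcal O=C_0$, and $\mathcal B$ acts on $H^*(C_0)[1/p]$ through this surjection.

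*Step 4: conclusion.* Each $z_{j,i}^n$ lies in $\mathfrak aS_\infty$. So $(S_\infty/\mathfrak aS_\infty)[1/p]$ is an Artinian local ring with residue field $E$. Consequently $(C^1/\mathfrak a)[1/p]$ is a successive extension of copies of $C_0[1/p]$, compatibly with $\mathcal B$. By Lemma 2.2.5 and the existence of $\pi$, hypothesis (2) of Proposition 4.3.1 holds.

The representation $\rho$ defines a point of $R_0$, and hence a prime of $R^1_\infty$ lying over $\mathfrak a$. By Proposition 4.3.1, this point is in the support of $H^*(C^1/\mathfrak a)[1/p]$, and therefore of $H^*(C_0)[1/p]$. Lemma 2.2.5 provides $\Pi$. ∎

### 4.5. The end of the proof

**Lemma 4.5.1.** *Let $F$, $\rho$ and $\pi$ be as in Theorem 4.1.1, with $p>2n$, but without assuming (1). There is a soluble CM extension $F_1/F$, completely split above $p$, over which (2) and (3) still hold, and over which Hypothesis 4.1.2 and all of Hypothesis 3.1.1 except possibly its part (3) are satisfied.*

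*Proof.* Let $D$ be the Galois closure over $\mathbf Q$ of the extension of $F(\zeta_p)$ cut out by $\bar\rho$. Call a prime $\ell\ne p$ bad if $\rho$ or $\pi$ is ramified above it. Choose a finite set $\Sigma_0$ of primes, neither bad nor ramified in $D$, which contains a decomposed generic prime and realizes every Frobenius class of $\mathrm{Gal}(D/\mathbf Q)$. A Galois extension of $\mathbf Q$ in which $\Sigma_0$ splits is linearly disjoint from $D$. So adjoining it preserves (2).

By [CHT, Lemma 4.1.2], there is a soluble totally real Galois extension $L/\mathbf Q$, of degree greater than $n^2[F:\mathbf Q]$, in which $p$ and $\Sigma_0$ split, and whose completions at the bad primes are as large as we please. This secures Hypothesis 4.1.2 and parts (2), (4) and (5) of Hypothesis 3.1.1.

For part (1) we adjoin three imaginary quadratic fields, as in [ACC, §6.5]. Let $N$ be divisible by $8p$, by the bad primes, by the primes in $\Sigma_0$ and by those ramified in $FL$. Choose primes $a_1,a_2,a_3\equiv-1\bmod N$ with
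$$a_2\equiv1\bmod a_1,\qquad a_3\equiv1\bmod a_2,\qquad a_3\equiv-1\bmod a_1.$$
Every prime dividing $N$ splits in each $\mathbf Q(\sqrt{-a_i})$. The primes $a_2,a_3,a_1$ split in the first, second and third of these fields respectively. Take $F_1=FL(\sqrt{-a_1},\sqrt{-a_2},\sqrt{-a_3})$. ∎

*Proof of Theorem 4.1.1.* Fix a place $v\nmid p$ where $\rho$ and $\pi$ are unramified. After one application of Lemma 4.5.1, the field is imaginary.

Put $s_\tau=\lambda_{\tau,1}+\lambda_{\tau c,1}$. Twisting by an algebraic Hecke character, which we may take to be unramified above $p$ and $v$, adds any prescribed integer to all the $s_\tau$. So we may assume that $\max_\tau s_\tau=0$.

By [Cl, Lemme 4.9], $\lambda_{\tau,i}+\lambda_{\tau c,n+1-i}$ is a constant $w$. Assumption (1) says that $2s_\tau-2w<p-2n$ for all $\tau$. Hence
$$-\lambda_{\tau,n}-\lambda_{\tau c,n}=s_\tau-2w\le-2w<p-2n,$$
and Hypothesis 3.1.1(3) holds. Apply Lemma 4.5.1 again, and then Proposition 4.4.1. Descending and untwisting gives $\Pi$, which does not depend on $v$, by strong multiplicity one.

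Our extensions split above $p$, so $\Pi$ is unramified there. The component $\Pi_v$ becomes unramified after base change, so its parameter has trivial monodromy operator. By Theorem 2.2.1 its semisimplification is unramified. Thus $\Pi_v$ is unramified. ∎

## 5. Applications

### 5.1. Compatible systems

A *very weakly compatible system* $\mathcal R$ of rank $2$ with Hodge–Tate numbers $\{0,1\}$ consists of a number field $M$, a finite set of bad places of $F$, polynomials $Q_v\in M[X]$ for the other places, and continuous semisimple representations $r_{\mathfrak l}:G_F\to\mathrm{GL}_2(\overline M_{\mathfrak l})$ for the primes $\mathfrak l|l$ of $M$. These satisfy:

- (i) if $v\nmid l$ is not bad, then $r_{\mathfrak l}$ is unramified at $v$, with Frobenius polynomial $Q_v$;
- (ii) $\det r_{\mathfrak l}$ has all Hodge–Tate numbers equal to $1$;
- (iii) for $l$ outside a set of density zero, $r_{\mathfrak l}$ is crystalline above $l$ with Hodge–Tate numbers $\{0,1\}$.

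By (i) and (ii), $\det r_{\mathfrak l}=\omega\epsilon^{-1}$ for a character $\omega:G_F\to M^\times$ of finite order. The system is *strongly irreducible* if, over each finite extension of $F$, the $r_{\mathfrak l}$ are irreducible for a set of $l$ of density one.

The system $\mathrm{Sym}^m\mathcal R|_{G_{F'}}$ is *automorphic* if, for some embedding $M\to\mathbf C$, there is a regular algebraic cuspidal $\pi$ over $F'$ which, at every place not above a bad place, is unramified with the corresponding Frobenius polynomial.

Call $\bar r:G_F\to\mathrm{GL}_2(\mathbf F_l)$ *big* if its image contains $\mathrm{SL}_2(\mathbf F_l)$ and all values of $\bar\epsilon\det\bar r$ are squares.

**Lemma 5.1.1.** *Let $\mathcal R$ satisfy (i) and (ii).*

1. *If some $r_{\mathfrak l}$ is reducible over a finite extension of $F$, then over that extension $\mathcal R$ is a sum of two algebraic Hecke characters.*
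2. *Otherwise, after enlarging $M$, the following holds for all $l$ split completely in $M$, outside a set of density zero. For every $\mathfrak l|l$, the representation $r_{\mathfrak l}$ is defined over $\mathbf Z_l$, and $\bar r_{\mathfrak l}$ is big.*

*Proof.* Part (1) follows from Henniart's theorem [He] that an abelian semisimple representation with Frobenius polynomials in a number field is locally algebraic.

In case (2), the Zariski closure of each image contains $\mathrm{SL}_2$. Choose two places, of different residue characteristics, where $Q_v$ has distinct roots. Adjoin to $M$ these roots, and the square roots of the values of $\omega$. Every $r_{\mathfrak l}$ is then defined over $M_{\mathfrak l}$. So the sums $\bigoplus_{\mathfrak l|l}r_{\mathfrak l}$ form a compatible system with rational coefficients.

Let $\Gamma_l$ be the image of this sum, and let $\mathbf G_l$ be the identity component of its Zariski closure. By [La, Theorem 3.17], for a set of $l$ of density one, the inverse image in $\mathbf G_l^{\rm sc}(\mathbf Q_l)$ of the adjoint image of $\Gamma_l\cap\mathbf G_l$ is hyperspecial. Its commutators map into $\Gamma_l$.

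If $l$ splits in $M$, each $\mathfrak l$ defines a projection of $\mathbf G_l^{\rm sc}$ onto a direct factor $\mathrm{SL}_2$ over $\mathbf Q_l$. The hyperspecial subgroup maps onto a conjugate of $\mathrm{SL}_2(\mathbf Z_l)$, which is topologically perfect for $l\ge5$. Finally, the values of $\omega$ are squares in $\mathbf F_l$. ∎

**Lemma 5.1.2.** *Let $\bar r$ be big, let $m\geq 1$ and $l>2m+3$, and let $F'/F$ be a finite extension such that $l$ is unramified in $F'$. Then $\mathrm{Sym}^m\bar r|_{G_{F'}}$ is decomposed generic, and has enormous image on $G_{F'(\zeta_l)}$.*

*Proof.* Let $F''$ be the Galois closure of $F'$ over $\mathbf Q$, and put $L=F''(\zeta_l)$. As $l$ is unramified in $F''$, the group $\bar r(G_{F''})$ contains an element of non-square determinant, which is not scalar. This group is normalized by $\mathrm{SL}_2(\mathbf F_l)$, and so contains it. Since $\mathrm{SL}_2(\mathbf F_l)$ is perfect, $\bar r(G_L)$ contains it too, and has projective image $\mathrm{PSL}_2(\mathbf F_l)$.

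For $l>2m+3$, the $m$-th symmetric power of a subgroup of $\mathrm{GL}_2(\mathbf F_l)$ containing $\mathrm{SL}_2(\mathbf F_l)$ is enormous [GN, Lemma 3.2.5].

Consider the finitely many $G_{\mathbf Q}$-conjugates of the projective representation of $G_L$. By Goursat's lemma, their joint image is a power of $\mathrm{PSL}_2(\mathbf F_l)$, and each conjugate is a coordinate projection followed by an automorphism. So some $\sigma\in G_L$ has order $(l-1)/2$ in all of them.

A prime $\ell$ with Frobenius $\sigma$ splits in $F'$ and is congruent to $1$ modulo $l$. At each place above it, the ratio of the eigenvalues of $\bar r$ has order $(l-1)/2>m$. So $\ell$ is decomposed generic for $\mathrm{Sym}^m\bar r$. ∎

### 5.2. Proof of the main theorem

We need two further results.

**(5.2.1)** Let $A/\mathbf Q$ be a non-CM elliptic curve, and let $F'$ be any CM field. Then $\mathrm{Sym}^mH^1(A)|_{G_{F'}}$ comes from a cuspidal representation of weight $0$, unramified where $A$ has good reduction.

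Indeed, $A$ is modular [BCDT], and newforms admit base change to every totally real field [Di]. Non-CM Hilbert modular forms of regular weight have cuspidal symmetric powers, compatible with the local correspondence everywhere [NT, Theorem A]. Quadratic base change then gives the assertion.

**(5.2.2)** (Moret-Bailly; see [BLGGT, Proposition 3.1.1].) Let $K/K_0$ and $K^{\rm av}/K$ be finite Galois extensions of number fields, and let $Z/K$ be smooth and geometrically connected. For finitely many places $\ell$ of $\mathbf Q$, let $L_\ell/\mathbf Q_\ell$ be finite Galois. For each $u|\ell$, let $\Omega_u\subset Z(K_uL_\ell)$ be non-empty, open and Galois stable. Then there is a finite extension $L/K$, Galois over $K_0$, linearly disjoint from $K^{\rm av}$ and with completions $K_uL_\ell$ at these places, and a point of $Z(L)$ lying in every $\Omega_u$.

**Proposition 5.2.3.** *Take the data of Theorem 1.0.1, with $F$ imaginary, but allow bad places above $\mathcal L_0$. Fix complex embeddings of the coefficient fields. There are primes $l_1,l_2$ lying below no bad place, and a CM extension $F^{\rm suff}/F$, Galois over $F_0$ and linearly disjoint from $F_0^{\rm avoid}$, with the following properties. Put $\mathcal L=\mathcal L_0\cup\{l_1,l_2\}$.*

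1. *$F^{\rm suff}/F$ is unramified above every prime of $\mathcal L$ lying below no bad place.*
2. *Let $F'\supset F^{\rm suff}$ be a CM field with $F'/F$ unramified above $l_1$ and $l_2$. There are cuspidal representations $\pi_i$ of weight $0$ over $F'$ whose Galois representations are the $\mathrm{Sym}^{m_i}r_{i,\mathfrak l}|_{G_{F'}}$. Each $\pi_i$ is unramified at the places above $\mathcal L$ which do not lie above a bad place of $\mathcal R_i$.*

*Proof.* Choose a non-CM elliptic curve $A/\mathbf Q$ with good reduction at $\mathcal L_0$. Choose distinct primes $l_1,l_2\notin\mathcal L_0$, greater than every $2m_i+3$, unramified in $F$, below no bad place, and of good reduction for $A$.

By [Se72] we may require that $A[l_1]^\vee$ be big over $F$. By Lemma 5.1.1 and (iii), we may require that each $\mathcal R_i$ have a member $r_i:G_F\to\mathrm{GL}_2(\mathbf Z_{l_2})$ which has big reduction and is crystalline with Hodge–Tate numbers $\{0,1\}$. This is the only use of (iii). Put $V_i=\bar r_i^\vee$.

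*The modular curves.* The Galois group scales the non-degenerate alternating $\mu_{l_2}$-valued pairings on $V_i$ by squares. Fix one class of such pairings modulo squares. Let $Y_i'/F$ classify elliptic curves $D$ with isomorphisms
$$\alpha_1:A[l_1]\cong D[l_1],\qquad\alpha_2:V_i\cong D[l_2],$$
where $\alpha_1$ respects the Weil pairings and $\alpha_2$ pulls the Weil pairing back into the fixed class.

The group $\mathbf F_{l_2}^\times$ acts freely by scaling $\alpha_2$, and permutes the geometric components transitively. So the quotient $Y_i$ is smooth and geometrically connected. A point of $Y_i$ over a field gives a pair $(D,\alpha_1)$ over that field, and an isomorphism $D[l_2]\cong V_i\otimes\varphi$ for a character $\varphi$. The character is trivial if the point lifts to $Y_i'$.

*Local points.* Let $w|\ell$ with $\ell\in\mathcal L$. We claim that $Y_i'$ has a point of good reduction over a finite extension of $F_w$, and that the extension can be taken unramified if $\ell$ lies below no bad place. If $\ell\ne l_2$, take $D=A$ over a field trivializing $V_i$ and $A[l_2]$.

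Suppose that $\ell=l_2$. By [Br], $r_i^\vee$ is the Tate module of an $\ell$-divisible group $\mathcal G/\mathcal O_{F_w}$, of height $2$ and dimension $1$. Over $\overline{\mathbf F}_\ell$ it is isomorphic to $D_0[\ell^\infty]$, for an ordinary or supersingular elliptic curve $D_0$. By Serre–Tate theory, $D_0$ lifts to a curve $D/W(\overline{\mathbf F}_\ell)$ with $D[\ell^\infty]\cong\mathcal G$.

Changing the isomorphism on the special fibre by an automorphism scales the resulting Weil pairing on $\mathcal G$ by its determinant or reduced norm, which can be any unit. So we can put $\alpha_2$ in the required class. The map $\alpha_1$ exists because both group schemes are constant. We have found a point over the completion of $F_w^{\rm nr}$. As $F_w^{\rm nr}$ is henselian and $Y_i'$ is smooth, there are points over $F_w^{\rm nr}$ arbitrarily close to it. This proves the claim.

*A global point.* Apply (5.2.2) to $F^+/F_0^+$ and $Z=\mathrm{Res}_{F/F^+}\prod_iY_i$, avoiding the Galois closure of $F_0^{\rm avoid}$. Take $L_\infty=\mathbf R$; real points exist because $F$ is imaginary. For $\ell\in\mathcal L$, take $L_\ell$ large enough for the claim, and unramified if $\ell$ lies below no bad place. Let $\Omega_u$ be the image of the set of points of good reduction on the $Y_i'$. It is open because $Y'_i\to Y_i$ is étale.

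Put $F^{\rm suff}=LF$. It satisfies (1). Over it we have elliptic curves $D_i$, with good reduction above $\mathcal L$, such that
$$D_i[l_1]\cong A[l_1],\qquad D_i[l_2]\cong V_i\otimes\varphi_i,$$
where $\varphi_i$ is unramified above $\mathcal L$.

*Changing the prime.* Let $F'$ be as in (2). Lemma 5.1.2 verifies hypothesis (2) of Theorem 4.1.1 at both $l_1$ and $l_2$. By (5.2.1) and that theorem with $p=l_1$, the representation $\mathrm{Sym}^{m_i}H^1(D_i)$ comes from a cuspidal representation over $F'$ of weight $0$, unramified above $\mathcal L$.

Now apply the theorem with $p=l_2$ to $\mathrm{Sym}^{m_i}(r_i\otimes\varphi_i^{-1})$, using the Teichmüller lift of $\varphi_i$. Untwisting gives $\pi_i$. By Chebotarev it matches every member of the compatible system. ∎

**Corollary 5.2.4.** *Let $\mathcal R$ be strongly irreducible, and let $v$ be a place which is not bad. Then every complex conjugate of a root of $Q_v$ has absolute value $q_v^{1/2}$.*

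*Proof.* We may assume that $F$ is imaginary. Fix a complex embedding of $M$. Apply Proposition 5.2.3 to $\mathrm{Sym}^m\mathcal R$, with $\mathcal L_0$ consisting of the residue characteristic of $v$. The resulting cuspidal representation is unramified above $v$, and is unitary because it has weight $0$.

At a place $w$, its Satake parameters have absolute value less than $q_w^{1/2}$ [JS, Corollary 2.5]. So each root $\alpha$ of $Q_v$ satisfies $|\alpha|^m<q_v^{(m+1)/2}$. Let $m$ tend to infinity, and note that the product of the two roots has absolute value $q_v$. ∎

*Proof of Theorem 1.0.1.* If $F$ is totally real, replace it by $F(\sqrt{-a})$, where $a\equiv3\bmod4$ is a prime outside $\mathcal L_0$ and unramified in $F_0^{\rm avoid}$. Replace $F_0^{\rm avoid}$ by $F_0^{\rm avoid}(\sqrt{-a})$. Now take $\mathcal L$, $F^{\rm suff}$ and $\pi_i$ from Proposition 5.2.3.

It remains to examine $\pi_{i,w}$ at each place $w$ not above a bad place of $\mathcal R_i$. Apply Theorem 2.2.1 with a coefficient prime not below $w$. It shows that the semisimplification of $\mathrm{rec}^T(\pi_{i,w})$ is unramified, with the required Frobenius polynomial. By Corollary 5.2.4, all the roots of this polynomial have the same absolute value. The monodromy operator is therefore zero, and $\pi_{i,w}$ is unramified. ∎

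*Proof of Corollary 1.0.2.* (1) The compatible system of a non-CM elliptic curve is strongly irreducible [Se72]. Theorem 1.0.1 makes each symmetric power automorphic over a Galois CM extension. By soluble descent and Brauer induction, as in [HSBT, Theorem 4.2], the partial $L$-function of $\mathrm{Sym}^m$ is holomorphic and non-zero on $\operatorname{Re}s\ge1+m/2$, for every $m\ge1$. Serre's criterion [Se68, Chapter I, Appendix] gives equidistribution.

(2) Let $\pi$ have weight $0$, and fix a finite place $v$. The central character is unitary, so $\pi_v$ is tempered if it is a twist of the Steinberg representation. Otherwise a soluble CM base change makes $\pi_v$ unramified. If cuspidality is lost, the base change is an isobaric sum of unitary characters, and we are done. So assume that $\pi_v$ is unramified. By Theorem 2.2.1 and [Cl, Théorème 3.13], $\pi$ gives a system $\mathcal R$ satisfying (i) and (ii), for which $v$ is not bad.

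In case (1) of Lemma 5.1.1, the roots of $Q_v$ have absolute values $q_v^{w_1/2}$ and $q_v^{w_2/2}$ for integers $w_1,w_2$. The bound of [JS] forces $w_1=w_2=1$.

In case (2), let $\mathfrak l|l$ be any sufficiently large prime supplied by that lemma. Lemma 5.1.2, Lemma 4.5.1 and Theorem 3.1.2, applied with $n=2$ and $\lambda=0$, show that $r_{\mathfrak l}$ is crystalline above $l$ with non-negative Hodge–Tate numbers. Their sum is $1$, so they are $0$ and $1$. This is all that the proof of Proposition 5.2.3 required of (iii). Corollary 5.2.4 therefore applies, and $\pi_v$ is tempered. ∎
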